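\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[heightrounded=true,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gbar}{\overline{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\numberwithin{equation}{section}

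\begin{document}

\title[Stable non-existence of CMC Cauchy hypersurfaces]{Stable non-existence of constant mean curvature Cauchy hypersurfaces in vacuum space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that vacuum space-times with a constant mean curvature Cauchy hypersurface are not generic, which proves a conjecture of Dilts and Holst. On a closed oriented three-manifold with $k\ge 2$ aspherical prime summands and no summand $S^2\times S^1$, the vacuum initial data fall into $2^k$ non-empty classes that are open and closed already in the $C^0$ topology. For all classes but two, the mean curvature changes sign on every space-like Cauchy hypersurface of the development. Any non-negative cosmological constant is allowed. The classes are told apart by the direction in which a small-slope limit of the prescribed mean curvature flow drifts on non-compact coverings of the initial hypersurface.
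\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main result}

This paper is concerned with the question whether a typical spatially closed vacuum space-time contains a Cauchy hypersurface of constant mean curvature (CMC). Such a hypersurface is presupposed in much of mathematical relativity, for instance in the parametrization of solutions to the constraint equations by Isenberg \cite{Is} and in every use of the mean curvature as a time function. We refer to Dilts and Holst \cite{DH} for a survey. \medskip

In the presence of barriers, CMC Cauchy hypersurfaces were constructed by Gerhardt \cite{Ge} and, by means of the prescribed mean curvature flow, by Ecker and Huisken \cite{EH}. Galloway and Ling \cite{GL} applied the flow to expanding future complete space-times. Gentile and Vertman \cite{GV} studied it for non-compact graphs of bounded geometry, and obtained convergence from a single barrier together with exponential decay of the speed. \medskip

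In the opposite direction, Bartnik \cite{Ba} found a dust space-time with spatial topology $T^3\# T^3$ and no CMC Cauchy hypersurface. Chru\'sciel, Isenberg and Pollack \cite{CIP} gave vacuum examples, and Ling and Ohanyan \cite{LO1,LO2} extended both constructions to further topologies. The vacuum examples rest on an exact symmetry that reverses time, and a perturbation destroys this symmetry. Andersson \cite{An} asked whether stable examples exist. Dilts and Holst regard genericity as the most important question about CMC hypersurfaces, and they conjecture in \cite[Conjecture 4.1]{DH} that there is a $C^{2,\alpha}$-open set of initial data whose developments contain none. \medskip

We prove this conjecture, and find in fact entire connected components of such vacuum data. The closest earlier result on components is due to Gl\"ockle \cite{Gl}. He showed by index theory that on an enlargeable spin manifold, strongly expanding and strongly contracting data cannot be joined through data obeying the strict dominant energy condition; see Ammann and Gl\"ockle \cite{AG} for the passage to the non-strict condition. In the present paper every aspherical summand receives a direction of time of its own. Recently Gicquaud and Gl\"ockle \cite{GG} asked whether the space of vacuum data has homotopy classes that do not come from CMC data. Our result provides such classes in degree zero.

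\subsection{Setting and notation}

An initial data set on a three-manifold is a pair $(g,K)$ of a smooth Riemannian metric and a smooth symmetric two-tensor. Its mean curvature, energy density and momentum density are
\begin{equation}\label{constraints}
H=\tr_g K,\qquad \mu=\tfrac12\bigl(R_g+H^2-|K|^2\bigr),\qquad J=\dive K-dH,
\end{equation}
where $R_g$ is the scalar curvature.

\begin{setting}\label{setting} We fix the following objects.
\begin{enumerate}
\item Let $M=M_1\#\cdots\# M_m$ with $m\ge2$, where each $M_j$ is a closed, connected, oriented, irreducible three-manifold that is not simply connected. The summands $M_1,\dots,M_k$ are aspherical, with $k\ge 1$, and the remaining ones have finite fundamental group. \medskip

\item Let $\cD(M)$ be the set of initial data on $M$ that satisfy the dominant energy condition $\mu\ge|J|$. For $\Lambda\ge0$ let $\cV_\Lambda(M)\subset\cD(M)$ be the set of vacuum data with cosmological constant $\Lambda$, that is with $\mu=\Lambda$ and $J=0$. Both sets carry the topology of uniform convergence of $g$ and $K$. \medskip

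\item A \emph{development} of $(g,K)\in\cD(M)$ is a smooth globally hyperbolic space-time $(N,\gbar)$ with a space-like Cauchy hypersurface that induces $(g,K)$, such that the Einstein tensor satisfies $G(V,W)\ge0$ for all future causal vectors $V,W$.
\end{enumerate}
\end{setting}

A subset that is open in the topology of (2) is also open in the $C^{2,\alpha}$ and $C^\infty$ topologies. The maximal globally hyperbolic vacuum development of data in $\cV_\Lambda(M)$ is a development in the sense of (3), since there $G=-\Lambda\gbar$.

\begin{notation}
Cauchy hypersurfaces are always smooth and space-like. Second fundamental forms refer to the future unit normal, so that $H>0$ means expansion. We write $\Delta=\dive\nabla$, which is opposite in sign to \cite{GV}. The flow parameter is $s$. Tensors on $M$ and their lifts to coverings are denoted by the same letter.
\end{notation}

\subsection{Statement of the main result}

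We have three main results, whose proofs are completed in \S\ref{final-section}. The first attaches a sign to each aspherical summand.

\begin{thm}\label{main-sign}
In Setting \ref{setting} there is a map $\sigma=(\sigma_1,\dots,\sigma_k):\cD(M)\to\{\pm1\}^k$ with the following properties.
\begin{enumerate}
\item The map $\sigma$ is locally constant.
\item If $\sigma_j(g,K)=+1$ for some $j$, then every Cauchy hypersurface in every development of $(g,K)$ has positive mean curvature at some point. If $\sigma_j(g,K)=-1$ for some $j$, then every such hypersurface has negative mean curvature at some point.
\item For every $\Lambda\ge0$, the restriction of $\sigma$ to $\cV_\Lambda(M)$ is surjective.
\end{enumerate}
\end{thm}

\noindent The second result contains the conjecture of Dilts and Holst. It applies for example to $M=T^3\#T^3$ and $\Lambda=0$.

\begin{thm}\label{main-open}
In Setting \ref{setting} let $k\ge2$ and $\Lambda\ge0$. Then $\cV_\Lambda(M)$ has $2^k-2$ disjoint, non-empty, open and closed subsets such that, for all data in these subsets, the mean curvature takes both signs on every Cauchy hypersurface of the maximal globally hyperbolic development. In particular these developments contain no CMC Cauchy hypersurface.
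\end{thm}

\noindent The third result shows that the symmetric examples are themselves stable, even under large deformations. It covers the vacuum data of \cite[\S5.1]{CIP} and of \cite[Theorem 2.1]{LO2}.

\begin{thm}\label{main-symmetric}
In Setting \ref{setting} let $(g,K)\in\cD(M)$, and assume that $\Phi^*g=g$ and $\Phi^*K=-K$ for a diffeomorphism $\Phi$ of $M$. Then $(g,K)$ has an open and closed neighbourhood in $\cD(M)$ such that, for all data in this neighbourhood, the mean curvature takes both signs on every Cauchy hypersurface of every development.
\end{thm}

\begin{rmk}
The time-like convergence condition, on which the earlier non-existence proofs depend and which fails for $\Lambda>0$, is not needed. On the other hand, our argument is three-dimensional and does not cover summands $S^2\times S^1$. We also do not claim that CMC hypersurfaces always exist in the two classes where all signs agree.
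\end{rmk}

\subsection{Distinct arguments due to the lack of symmetry and of barriers}

The route to the conjecture suggested in \cite{DH} requires control of the Einstein evolution for infinite time. We work on one Cauchy hypersurface at a time instead. Let us list the steps and indicate what is taken from elsewhere. \medskip

\emph{i)} Let $\widehat X$ be an infinite cyclic covering of a finite covering of $M$. It is non-compact and of bounded geometry. In the auxiliary product space-time $(\R\times\widehat X,-dt^2+g)$, the graph of a function $y$ moves by prescribed mean curvature flow if
\[
\partial_sy=\sqrt{1-|\nabla y|^2}\,\Bigl(\dive\frac{\nabla y}{\sqrt{1-|\nabla y|^2}}-\mathcal H\Bigr).
\]
We prescribe $\mathcal H=-H|\nabla y|$ and put $y=\varepsilon u$. To leading order in $\varepsilon$ this gives
\begin{equation}\label{flow-intro}
\partial_su=\Delta u+H|\nabla u|,
\end{equation}
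which is the flow we study, for graphs of linear growth with periodic slope. As in \cite[\S8]{GV}, we follow the supremum and infimum of the speed and integrate an exponential decay estimate in place of a missing barrier. Because the speed is periodic, the classical maximum principle takes over the role that the Omori--Yau principle has there. \medskip

\emph{ii)} In \cite{GV} a curvature assumption drives the speed to zero. Here only the oscillation of the speed decays, and the speed tends to a constant which we call the \emph{drift}. Such constants are familiar for viscous Hamilton--Jacobi equations, see e.g.\ Barles and Souganidis \cite{BaSo}. Our main observation is that the sign of the drift is a deformation invariant of initial data. \medskip

\emph{iii)} If the drift vanishes, the flow converges to a space-time harmonic function in the sense of Hirsch, Kazaras and Khuri \cite{HKK}. We exclude this with their extension of the level set method that Stern \cite{St} introduced for circle-valued harmonic maps. The covering is chosen so that no regular level set has a spherical component. \medskip

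\emph{iv)} A positive drift is certified by a subsolution that is constant near any given finite set of points. Hence the sign is unaffected by whatever is glued in near these points, and no estimates on the gluing necks are required.

\subsection{Outline of the paper}

In \S\ref{geometry-section} we join any two Cauchy hypersurfaces by a path and select the coverings. In \S\ref{max-section} we record the maximum principles, and in \S\ref{flow-section} we prove long time existence and convergence for \eqref{flow-intro}. The drift is shown to be continuous in \S\ref{continuity-section} and non-zero in \S\ref{nonvanishing-section}. In \S\ref{gluing-section} we construct vacuum data with prescribed signs. The main results are deduced in \S\ref{final-section}.

\section{Geometry of Cauchy hypersurfaces and their coverings}\label{geometry-section}

\subsection{Paths of Cauchy hypersurfaces}

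\begin{lem}\label{path}
Let $(N,\gbar)$ be a development of $(g,K)\in\cD(M)$ and let $S_1\subset N$ be a Cauchy hypersurface. Then there is a continuous path in $\cD(M)$ from $(g,K)$ to the data induced by an embedding of $M$ onto $S_1$.
\end{lem}

\begin{proof}
Let $S_0\cong M$ be the initial hypersurface. By Bernal and S\'anchez \cite[Theorem 1.2]{BeSa}, for $i=0,1$ there is a smooth surjective function $\tau_i:N\to\R$ with past-directed time-like gradient, whose level sets are Cauchy hypersurfaces and whose zero set is $S_i$. The gradient lines of $\tau_0$ identify $N$ with $\R\times M$, and the lines $\R\times\{x\}$ are inextendible time-like curves.

For $t\in[0,1]$ the function $\tau_t=(1-t)\tau_0+t\tau_1$ has past-directed time-like gradient. Along each line it has positive derivative and runs from $-\infty$ to $+\infty$. By the implicit function theorem, $\{\tau_t=0\}$ is a space-like graph over $M$ that depends smoothly on $t$. The induced data lie in $\cD(M)$ by the Gau\ss\ and Codazzi equations.
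\end{proof}

\subsection{Test classes}

\begin{defn}\label{test-def}
A \emph{test class} is a pair $(X,a)$ of a finite connected covering $X\to M$ and a non-zero class $a\in H^1(X;\Z)$, such that every smoothly embedded two-sphere in $X$ is the boundary of a compact connected domain on which $a$ vanishes.
\end{defn}

We think of $M$ as a chain, in which $M_j$ is joined to $M_{j+1}$ by a neck after small disjoint balls have been removed. Let $P_j\subset M_j$ be the set of centres of these balls. The collapse map $p_j:M\to M_j$ is the identity on the complement of the balls in $M_j$ and sends the rest of $M$ into the balls. By the disc theorem, $M$ and the homotopy classes of the $p_j$ do not depend on the position and the size of the balls.

Every closed aspherical three-manifold has a finite covering with positive first Betti number. This follows from geometrization and the work of Agol \cite{Ag}, see \cite{AFW}; for $T^3$ no covering is needed. For each $j\le k$ we fix a finite connected covering $\widetilde M_j\to M_j$ and a class $0\ne\widetilde a_j\in H^1(\widetilde M_j;\Z)$. Let $X_j\to M$ be the pull-back of this covering by $p_j$, and let $a_j\in H^1(X_j;\Z)$ be the pull-back of $\widetilde a_j$. Thus $X_j$ is the connected sum of $\widetilde M_j$ with copies of the $M_i$, $i\neq j$, attached at the points above $P_j$.

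\begin{prop}\label{test-exist}
Each $(X_j,a_j)$ is a test class. No finite covering of $M$ is aspherical.
\end{prop}

\begin{proof}
The fundamental group of a closed aspherical three-manifold has one end. Hence, like a finite group, it is neither infinite cyclic nor a non-trivial free product. Since $\pi_1(M)$ is a non-trivial free product, neither $M$ nor any of its coverings is aspherical.

Write $\pi_1(X_j)=G_0*G_1*\cdots*G_l$, where $G_0=\pi_1(\widetilde M_j)$ and the other factors belong to the other summands. As a homomorphism to $\Z$, the class $a_j$ is non-zero on $G_0$ and zero on $G_1,\dots,G_l$. By the Kurosh subgroup theorem, whenever $\pi_1(X_j)$ is written as a free product of two groups, each $G_i$ is conjugate to a subgroup of one of them.

Let $\Sigma\subset X_j$ be an embedded sphere. If $\Sigma$ did not separate, then $\pi_1(X_j)=A*\Z$ for some group $A$, and all $G_i$ would be conjugate into $A$. The surjection onto $\Z$ would then vanish on a generating set, which is absurd. So $\Sigma$ divides $X_j$ into domains $D$ and $D'$, and $\pi_1(X_j)=\pi_1(D)*\pi_1(D')$. We label them so that $G_0$ is conjugate into $\pi_1(D')$.

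Let $q:\pi_1(X_j)\to\pi_1(D)$ be the retraction that kills $\pi_1(D')$. If $G_i$ is conjugate into $\pi_1(D')$, then $q$ is trivial on $G_i$. Otherwise $i\ne0$ and $G_i$ is conjugate into $\pi_1(D)$, so that $a_j\circ q=a_j=0$ on $G_i$. Hence $a_j\circ q=0$, which means that $a_j$ vanishes on $D$.
\end{proof}

\section{Maximum principles and the Krylov--Safonov estimate}\label{max-section}

In \S\ref{max-section}--\S\ref{continuity-section}, $(X,g)$ is any closed connected Riemannian three-manifold, $H$ is a smooth function on $X$, and $a\in H^1(X;\R)$. We fix a smooth closed one-form $\omega_0$ representing $a$ and set
\[
\cZ(a)=\{\omega_0+df\mid f\in C^2(X)\},\qquad Q(\omega)=\dive\omega+H|\omega|.
\]
For $\omega\in\cZ(a)$ and $w\in C^2(X)$ we have
\begin{equation}\label{linear}
Q(\omega+dw)-Q(\omega)=\Delta w+\langle b,dw\rangle,\qquad b=H\,\frac{2\omega+dw}{|\omega+dw|+|\omega|},
\end{equation}
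with $b=0$ where the denominator vanishes. The form $b$ is measurable and $|b|\le\|H\|_\infty$.

\begin{lem}\label{comparison}
Let $\omega,\eta\in\cZ(a)$ and assume that $Q(\omega)=c$ is constant. Then
\[
\min_XQ(\eta)\le c\le\max_XQ(\eta).
\]
If $Q(\eta)$ is constant as well, then $\eta=\omega$.
\end{lem}

\begin{proof}
Write $\eta=\omega+dw$ and evaluate \eqref{linear} at a maximum point and at a minimum point of $w$. This gives the inequalities. If $Q(\eta)$ is constant, it therefore equals $c$. Then $\Delta w+\langle b,dw\rangle=0$, and $w$ is constant by the strong maximum principle.
\end{proof}

For a function $w$ on $X\times[0,\infty)$ we denote by $w_{\sup}(s)$ and $w_{\inf}(s)$ its supremum and infimum at time $s$, and by $\osc w(s)$ their difference.

\begin{lem}\label{oscillation}
There is $\theta\in(0,1)$, depending only on $(X,g)$ and $\|H\|_\infty$, with the following property. Let $w$ be a classical solution of $\partial_sw=\Delta w+\langle b,dw\rangle$ on $X\times[0,\infty)$, where $b$ is measurable and $|b|\le\|H\|_\infty$. Then $w_{\sup}$ is non-increasing, $w_{\inf}$ is non-decreasing, and
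\[
\osc w(s+1)\le\theta\,\osc w(s)\qquad\text{for all }s\ge0.
\]
\end{lem}

\begin{proof}
The monotonicity is the parabolic maximum principle. The Harnack inequality of Krylov and Safonov \cite{KS}, applied along finite chains of coordinate balls, gives a constant $A>1$ with the stated dependence such that
\[
z_{\sup}\bigl(s+\tfrac12\bigr)\le A\,z_{\inf}(s+1)
\]
for every non-negative solution $z$ on $X\times[s,s+1]$. We apply this to $w-w_{\inf}(s)$ and to $w_{\sup}(s)-w$, whose sum is the constant $\osc w(s)$. Adding the two inequalities gives
\[
\osc w(s)\le A\bigl(\osc w(s)-\osc w(s+1)\bigr),
\]
and we may take $\theta=1-1/A$.
\end{proof}

\section{Long time existence and convergence of the flow}\label{flow-section}

We consider the initial value problem
\begin{equation}\label{flow}
\partial_sf=Q(\omega_0+df),\qquad f(\cdot,0)=0.
\end{equation}
If $a$ is integral and non-zero, then $\omega_0$ has a primitive $u_0$ on the associated infinite cyclic covering, and \eqref{flow} says that $u=u_0+f$ solves \eqref{flow-intro}.

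\begin{prop}\label{existence}
The problem \eqref{flow} has a solution on $X\times[0,\infty)$, which lies in the parabolic H\"older space $C^{2+\alpha,1+\alpha/2}(X\times[0,T])$ for all $T>0$ and $\alpha\in(0,1)$.
\end{prop}

\begin{proof}
The equation reads $(\partial_s-\Delta)f=F(f)$ with $F(f)=\dive\omega_0+H|\omega_0+df|$. The map $F:C^1(X)\to C^0(X)$ is globally Lipschitz with constant $\|H\|_\infty$. Moreover $\|e^{t\Delta}\|_{C^0\to C^1}\le Ct^{-1/2}$ for $0<t\le1$. Hence, for any initial value $f_0\in C^1(X)$, the map
\[
f\longmapsto e^{s\Delta}f_0+\int_0^se^{(s-t)\Delta}F(f(t))\,dt
\]
is a contraction of $C([0,T_0];C^1(X))$, with $T_0>0$ independent of $f_0$. By iteration we obtain a solution for all times. On $X\times[0,T]$ the function $F(f)$ is bounded, so the parabolic $L^p$ estimates show that $df$ is of class $C^{\alpha,\alpha/2}$. The same is then true of $F(f)$, and the Schauder estimates give the claim.
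\end{proof}

\noindent Next we show that the speed becomes constant at an exponential rate.

\begin{prop}\label{speed}
There are $c\in\R$ and $C,\delta>0$ such that $|\partial_sf-c|\le Ce^{-\delta s}$ on $X\times[0,\infty)$.
\end{prop}

\begin{proof}
By \eqref{linear}, Lemma \ref{oscillation} applies to the difference quotients
\[
h^{-1}\bigl(f(\cdot,s+h)-f(\cdot,s)\bigr),\qquad h>0.
\]
As $h\to0$ these converge locally uniformly to $v=\partial_sf$, so the conclusions of the lemma hold for $v$. The intervals $[v_{\inf}(s),v_{\sup}(s)]$ are therefore nested, and their lengths decay exponentially. Let $c$ be their common point.
\end{proof}

\noindent This decay yields the $C^0$ estimate without any barrier, and with it convergence.

\begin{thm}\label{convergence}
As $s\to\infty$, the function $f(\cdot,s)-cs$ converges in $C^1(X)$ to a limit $f_*$, which lies in $W^{3,p}(X)$ for all $p<\infty$. The form $\omega=\omega_0+df_*\in\cZ(a)$ solves
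\begin{equation}\label{translator}
\dive\omega+H|\omega|=c
\end{equation}
and is smooth where it does not vanish. The pair $(\omega,c)$ is the only solution of \eqref{translator} in $\cZ(a)\times\R$.
\end{thm}

\begin{proof}
Put $\bar f=f-cs$. Integrating the estimate of Proposition \ref{speed} in time, we see that $\bar f$ is bounded and converges uniformly. At each time, \eqref{flow} gives $|\Delta\bar f|\le C(1+|d\bar f|)$ with $C$ independent of $s$. The elliptic $L^p$ estimates and interpolation then bound $\bar f(\cdot,s)$ in $W^{2,p}(X)$, uniformly in $s$. Taking $p>3$, we find that the convergence holds in $C^1(X)$ and that
\[
\Delta f_*=c-\dive\omega_0-H|\omega|
\]
in the weak sense. The right hand side is H\"older continuous, so $f_*\in C^{2}(X)$. The right hand side is then Lipschitz, so $f_*\in W^{3,p}(X)$. Where $\omega\ne0$ the nonlinearity is smooth, and so is $f_*$. Uniqueness follows from Lemma \ref{comparison}.
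\end{proof}

\begin{defn}
The number $c=c(a;g,H)$ in \eqref{translator} is the \emph{drift} of the class $a$.
\end{defn}

By uniqueness, the drift is unchanged when $a$, $g$ and $H$ are pulled back by the same diffeomorphism. Integrating \eqref{translator} we find
\begin{equation}\label{integrated}
c(a;g,H)\vol(X,g)=\int_XH|\omega|\dvol_g,
\end{equation}
and replacing $\omega$ by $-\omega$ we find
\begin{equation}\label{reversal}
c(-a;g,-H)=-c(a;g,H).
\end{equation}

\section{$C^0$-stability: Continuity of the drift}\label{continuity-section}

\begin{prop}\label{continuity}
Let $g_i$ be smooth metrics and $H_i$ smooth functions on $X$ with $g_i\to g$ and $H_i\to H$ uniformly. Then $c(a;g_i,H_i)\to c(a;g,H)$.
\end{prop}

\begin{proof}
It suffices to prove convergence along a subsequence of any given subsequence. Let $(\omega_0+df_i,c_i)$ solve \eqref{translator} for $(g_i,H_i)$, normalized by $\int_Xf_i\dvol_g=0$. With all Lebesgue norms taken with respect to $g$, we put
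\[
t_i=\bigl(1+\|f_i\|_{L^2}\bigr)^{-1},\qquad\varphi_i=t_if_i,\qquad\eta_i=t_i\omega_0+d\varphi_i,\qquad\gamma_i=t_ic_i.
\]
Then $t_i+\|\varphi_i\|_{L^2}=1$. Since $Q$ is positively homogeneous, we have for all $\zeta\in W^{1,2}(X)$
\begin{equation}\label{weak}
\int_X\langle\eta_i,d\zeta\rangle_{g_i}\dvol_{g_i}=\int_X\bigl(H_i|\eta_i|_{g_i}-\gamma_i\bigr)\zeta\dvol_{g_i}.
\end{equation}
The choice $\zeta=1$ gives $|\gamma_i|\le C\|\eta_i\|_{L^2}$. The choice $\zeta=\varphi_i$, for which $d\zeta=\eta_i-t_i\omega_0$, then gives $\|\eta_i\|_{L^2}^2\le C\|\eta_i\|_{L^2}$. Here $C$ does not depend on $i$. After passing to a subsequence, $t_i\to t$, $\gamma_i\to\gamma$, and $\varphi_i\to\varphi$ weakly in $W^{1,2}$ and strongly in $L^2$. The limit $\varphi$ has mean value zero, and $t+\|\varphi\|_{L^2}=1$.

Set $\eta=t\omega_0+d\varphi$. For $\zeta=\varphi_i-\varphi$ the right hand side of \eqref{weak} tends to zero, and $d\zeta=\eta_i-\eta-(t_i-t)\omega_0$. Therefore
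\[
\int_X\langle\eta_i,\eta_i-\eta\rangle_{g_i}\dvol_{g_i}\longrightarrow0.
\]
The same holds with $\eta$ in the first slot, because $\eta_i\to\eta$ weakly and $g_i\to g$ uniformly. Hence $\eta_i\to\eta$ strongly in $L^2$. Passing to the limit in \eqref{weak}, we obtain in the weak sense
\[
\Delta\varphi=\gamma-t\dive\omega_0-H|\eta|.
\]
Elliptic regularity gives successively $\varphi\in W^{2,2}\subset W^{1,6}$, then $\varphi\in W^{2,6}\subset C^{1,1/2}$, and then $\varphi\in C^2$. Thus $Q(\eta)=\gamma$ holds classically.

Suppose that $t=0$. Then $\eta\in\cZ(0)$, and Lemma \ref{comparison} with $\omega=0$ gives $\eta=0$. So $\varphi=0$, contradicting $\|\varphi\|_{L^2}=1$. Hence $t>0$, and $(\eta/t,\gamma/t)$ solves \eqref{translator} in $\cZ(a)\times\R$. We conclude that $c_i=\gamma_i/t_i\to\gamma/t=c(a;g,H)$.
\end{proof}

\section{Dominant energy: The drift does not vanish}\label{nonvanishing-section}

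We return to Setting \ref{setting}. The aim of this section is the following theorem.

\begin{thm}\label{nonvanishing}
Let $(X,a)$ be a test class and $(g,K)\in\cD(M)$. Then $c(a;g,H)\ne0$.
\end{thm}

Assume for the rest of the section that the drift is zero, and let $\omega$ be the solution of \eqref{translator}. Since $a$ is integral, $\omega=du$ for a map $u:X\to\R/\Z$ of class $W^{3,p}$, and
\begin{equation}\label{harmonic}
\Delta u=-H\rho,\qquad\text{where }\rho:=|\nabla u|.
\end{equation}
The open set $\Omega=\{\rho>0\}$ is non-empty because $a\ne0$, and $u$ is smooth on $\Omega$.

\subsection{Topology of the level sets}

\begin{lem}\label{no-spheres}
If $t$ is a regular value of $u$, then no component of $\Sigma_t=u^{-1}(t)$ is a sphere. In particular $\chi(\Sigma_t)\le0$.
\end{lem}

\begin{proof}
Suppose that a component $\Sigma$ is a sphere. By Definition \ref{test-def}, $\Sigma=\partial D$ for a compact connected domain $D$ on which $\omega$ has a real-valued primitive $w$. This function is constant on $\Sigma$, and by \eqref{harmonic} it solves $\Delta w+\langle b,dw\rangle=0$ with bounded $b$. By the maximum principle $w$ is constant on $D$. Then $\omega=0$ along $\Sigma$, although $t$ is regular. The last claim follows because $\Sigma_t$ is closed and orientable.
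\end{proof}

\subsection{Laplacian of the slope}

On $\Omega$ let $\nu=\nabla u/\rho$, let $\kappa$ be the Gau\ss\ curvature of the level surfaces of $u$, and put
\[
T=\nabla^2u+\rho K,\qquad Y=\nabla\rho+K(\nabla u,\cdot)^\sharp.
\]
The next identity is the pointwise form of \cite[Proposition 3.2]{HKK}. We include its short derivation.

\begin{lem}\label{identity}
On $\Omega$ we have
\[
\dive Y=\frac{|T|^2}{2\rho}+\mu\rho+J(\nabla u)-\kappa\rho.
\]
\end{lem}

\begin{proof}
Write $u_{\nu\nu}=\nabla^2u(\nu,\nu)$ and note that $d\rho=\nabla^2u(\nu,\cdot)$. The second fundamental form $A$ of a level surface satisfies
\[
\rho^2|A|^2=|\nabla^2u|^2-2|\nabla\rho|^2+u_{\nu\nu}^2,\qquad\rho\tr A=\Delta u-u_{\nu\nu},
\]
and the Gau\ss\ equation reads $2\ric(\nu,\nu)=R_g-2\kappa+(\tr A)^2-|A|^2$. We insert these relations into the Bochner formula
\begin{equation}\label{bochner}
\tfrac12\Delta\rho^2=|\nabla^2u|^2+\langle\nabla u,\nabla\Delta u\rangle+\ric(\nabla u,\nabla u)
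\end{equation}
and obtain
\[
\rho\Delta\rho=\tfrac12|\nabla^2u|^2+\langle\nabla u,\nabla\Delta u\rangle-u_{\nu\nu}\Delta u+\tfrac12(\Delta u)^2+\rho^2\bigl(\tfrac12R_g-\kappa\bigr).
\]
By \eqref{harmonic}, the second and third terms on the right add up to $-\rho\,dH(\nabla u)$. Thus
\[
\Delta\rho=\frac{|\nabla^2u|^2}{2\rho}-dH(\nabla u)+\frac\rho2\bigl(R_g+H^2\bigr)-\kappa\rho.
\]
The divergence of $K(\nabla u,\cdot)^\sharp$ is $\langle K,\nabla^2u\rangle+(\dive K)(\nabla u)$. Adding it, completing the square and using \eqref{constraints} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{nonvanishing}}

To integrate across the critical set we regularize as in \cite{St}. For $\varepsilon>0$ put $\rho_\varepsilon=(\rho^2+\varepsilon^2)^{1/2}$, which lies in $W^{2,p}(X)$, and put $Y_\varepsilon=\nabla\rho_\varepsilon+K(\nabla u,\cdot)^\sharp$. Since $u\in W^{3,p}$, formula \eqref{bochner} holds almost everywhere on $X$. Its left hand side equals $\rho_\varepsilon\Delta\rho_\varepsilon+|\nabla\rho_\varepsilon|^2$. With $\psi=\rho+|\nabla^2u|$ we have almost everywhere
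\[
|\nabla\rho_\varepsilon|\le|\nabla^2u|,\qquad|\nabla\Delta u|\le C\psi,\qquad\rho\le\rho_\varepsilon.
\]
It follows that, with a constant $C$ independent of $\varepsilon$,
\begin{equation}\label{lower}
\dive Y_\varepsilon\ge-C\psi\qquad\text{almost everywhere on }X.
\end{equation}

The Morse--Sard theorem holds for real-valued functions of class $W^{3,p}_{\mathrm{loc}}$, $p>3$, in dimension three, see \cite{DP,Fi}. Hence the open set $\mathcal R\subset\R/\Z$ of regular values of $u$ has full measure. Let $I\subset\mathcal R$ be compact. Then $E=u^{-1}(I)$ is a compact subset of $\Omega$. The integral of $\dive Y_\varepsilon$ over $X$ vanishes, so \eqref{lower} gives
\[
\int_E\dive Y=\lim_{\varepsilon\to0}\int_E\dive Y_\varepsilon\le C\int_{X\setminus E}\psi.
\]
By the coarea formula, the Gau\ss--Bonnet theorem and Lemma \ref{no-spheres},
\[
\int_E\kappa\rho=2\pi\int_I\chi(\Sigma_t)\,dt\le0.
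\]
Moreover $\mu\rho+J(\nabla u)\ge0$ by the dominant energy condition. Lemma \ref{identity} now yields
\begin{equation}\label{T-bound}
\int_E\frac{|T|^2}{2\rho}\le C\int_{X\setminus E}\psi.
\end{equation}

Let $I$ exhaust $\mathcal R$. Since $u$ is a submersion on $\Omega$, the sets $E$ exhaust $\Omega$ up to a null set. The derivative of the $C^1$ form $\omega$ vanishes almost everywhere on its zero set, so $\psi=0$ almost everywhere on $X\setminus\Omega$. Thus the right hand side of \eqref{T-bound} tends to zero, and $T=0$ on $\Omega$.

In particular $d\rho=-\rho K(\nu,\cdot)$, so $d\log\rho$ is bounded on $\Omega$. Hence $\rho$ cannot tend to zero along a path of finite length in $\Omega$, and therefore $\Omega=X$. The map $u$ is then a smooth submersion of a closed manifold onto the circle, and so it is a fibre bundle. By Lemma \ref{no-spheres} the components of its fibres are aspherical. Consequently $X$ is aspherical, which contradicts Proposition \ref{test-exist}. \qed

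\section{Connected sums: Prescribing the sign of the drift}\label{gluing-section}

\subsection{Subsolutions that vanish near given points}

\begin{prop}\label{subsolution}
Let $(X,g)$, $H$ and $a$ be as in \S\ref{max-section}, and let $P\subset X$ be finite.
\begin{enumerate}
\item If $c(a;g,H)>0$, then some $\eta\in\cZ(a)$ vanishes near $P$ and satisfies $Q(\eta)\ge0$.
\item If $c(a;g,H)<0$, then some $\eta\in\cZ(a)$ vanishes near $P$ and satisfies $Q(\eta)\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{reversal}, the second statement follows from the first one applied to $(-a,-H)$. So let $\omega$ solve \eqref{translator} with $c>0$, and let $r$ be the distance to $P$. Near $P$ we have $\Delta r=2/r+O(r)$, and therefore
\[
\Delta\bigl(-r^{-1/2}\bigr)-\|H\|_\infty\bigl|d\bigl(r^{-1/2}\bigr)\bigr|=\tfrac14r^{-5/2}+O\bigl(r^{-3/2}\bigr).
\]
Choose $r_0>0$ so small that this expression is positive for $0<r\le r_0$ and that $B=\{r\le r_0\}$ is a union of disjoint smooth geodesic balls. Let $\phi$ be a smooth function on $X\setminus P$ that equals $-r^{-1/2}$ on $B\setminus P$. Then $\Delta\phi-\|H\|_\infty|d\phi|\ge-C$ on $X\setminus P$ for some $C>0$. With $\varepsilon=c/C$, formula \eqref{linear} gives
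\[
Q(\omega+\varepsilon\,d\phi)\ge c-\varepsilon C=0\qquad\text{on }X\setminus P.
\]

On $B$ write $\omega=du$ with a real-valued function $u$, and put $w=u+\varepsilon\phi$. Then $w\to-\infty$ at $P$. Choose $L\in\R$ such that $w>L+1$ on $\{r_0/2\le r\le r_0\}$. Let $\beta:\R\to\R$ be smooth, convex and non-decreasing, constant on $(-\infty,L]$, and equal to the identity on $[L+1,\infty)$. We define
\[
f=\begin{cases}\beta(w)-u&\text{on }B\setminus P,\\ \varepsilon\phi&\text{on }X\setminus B.\end{cases}
\]
The two expressions agree on $\{r_0/2\le r\le r_0\}$, and $\beta(w)$ is constant near $P$. Thus $f$ extends to a $C^2$ function on $X$, and $\eta=\omega+df\in\cZ(a)$ vanishes near $P$. Outside $B$ we have $\eta=\omega+\varepsilon\,d\phi$. On $B\setminus P$ we have $\eta=\beta'(w)\,dw$, so that
\[
Q(\eta)=\beta'(w)\,Q(\omega+\varepsilon\,d\phi)+\beta''(w)|dw|^2\ge0.\qedhere
\]
\end{proof}

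\begin{cor}\label{inherit}
Let $j\le k$, and let $(g_j,K_j)$ be initial data on $M_j$ whose mean curvature $H_j$ vanishes nowhere. Then there is $r_j>0$ with the following property. Let $B_j$ be a union of balls of radius less than $r_j$ about the points of $P_j$, and form $M$ by attaching the other summands inside $B_j$. If $(g,K)\in\cD(M)$ agrees with $(g_j,K_j)$ on $M_j\setminus B_j$, then $c(a_j;g,H)$ has the same sign as $H_j$.
\end{cor}

\begin{proof}
We treat the case $H_j>0$; the other case is the same with all inequalities reversed. Since $\widetilde a_j\ne0$, formula \eqref{integrated} gives $c(\widetilde a_j;g_j,H_j)>0$ on $\widetilde M_j$. Let $\eta$ be given by Proposition \ref{subsolution} for the finite set of points above $P_j$. Choose $r_j$ so that $\eta$ vanishes within distance $2r_j$ of these points.

The pull-back of $\eta$ to $X_j$ equals $\eta$ above $M_j\setminus B_j$ and is zero elsewhere. It belongs to $\cZ(a_j)$, and on its support the data are unchanged. So it satisfies $Q\ge0$ with respect to $(g,H)$, and Lemma \ref{comparison} gives $c(a_j;g,H)\ge0$. Equality is excluded by Theorem \ref{nonvanishing}.
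\end{proof}

\subsection{Vacuum data with prescribed signs}

Killing initial data (KIDs) of vacuum data on an open set are the pairs $(\ell,V)$, consisting of a function and a vector field, in the kernel of the formal adjoint of the linearized constraint map. We only need the first of the KID equations, see \cite[(5.3)]{BCS}:
\begin{equation}\label{KID}
\mathcal L_Vg=-2\ell K.
\end{equation}
We use the following two results.

\begin{thm}[Beig, Chru\'sciel and Schoen {\cite[Theorem 2.1]{BCS}}]\label{BCS-thm}
Let $p$ be a point of a smooth Riemannian three-manifold. After a smooth perturbation of the metric, arbitrarily small in $C^5$ and supported arbitrarily close to $p$, there is a neighbourhood of $p$ in which no open subset carries a non-zero conformal Killing field.
\end{thm}

\begin{thm}[Chru\'sciel, Isenberg and Pollack {\cite[Theorem 1.1]{CIP}}]\label{CIP-thm}
Consider smooth vacuum data with the same cosmological constant on two manifolds. In each of them let an open set $U_i$, $i=1,2$, be given that has compact closure, smooth boundary and no non-zero KIDs. Then the connected sum, taken at any points of $U_1$ and $U_2$, carries smooth vacuum data with that cosmological constant which agree with the given data outside $U_1\cup U_2$.
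\end{thm}

\begin{prop}\label{realization}
Let $\Lambda\ge0$ and $e_1,\dots,e_k\in\{\pm1\}$. Then there is $(g,K)\in\cV_\Lambda(M)$ such that $c(a_j;g,H)$ has sign $e_j$ for every $j\le k$.
\end{prop}

\begin{proof}
Put $e_j=1$ for $k<j\le m$. By Aubin \cite{Au}, each $M_j$ carries a metric of negative scalar curvature. We perturb it as in Theorem \ref{BCS-thm} at the points of $P_j$, keeping the scalar curvature negative. By the negative case of the Yamabe problem, the perturbed metric is conformal to a metric $g_j$ with $R_{g_j}=-6$. Conformal Killing fields depend only on the conformal class, so $g_j$ has none on small balls about the points of $P_j$. We set
\[
K_j=e_j\sqrt{1+\Lambda/3}\;g_j.
\]
By \eqref{constraints} these data have $\mu=\Lambda$ and $J=0$, and their mean curvature is a non-zero constant of sign $e_j$.

Let $(\ell,V)$ be a KID on a small ball about a point of $P_j$. By \eqref{KID}, $V$ is a conformal Killing field. Hence $V=0$, and then $\ell=0$. We may therefore apply Theorem \ref{CIP-thm} a total of $m-1$ times, to pairwise disjoint balls that are as small as we like, attaching the necks compatibly with the orientations. The result is $(g,K)\in\cV_\Lambda(M)$, equal to $(g_j,K_j)$ on $M_j$ outside these balls. Corollary \ref{inherit} completes the proof.
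\end{proof}

\section{Non-existence of CMC Cauchy hypersurfaces}\label{final-section}

We first collect what the previous sections say about a single test class.

\begin{thm}\label{one-class}
Let $(X,a)$ be a test class. Then the function
\[
\sigma_a:\cD(M)\to\{\pm1\},\qquad\sigma_a(g,K)=\operatorname{sign}c(a;g,\tr_gK),
\]
is well defined and locally constant. On every Cauchy hypersurface of every development of $(g,K)$ there is a point where the mean curvature is non-zero and has the sign $\sigma_a(g,K)$.
\end{thm}

\begin{proof}
The drift is non-zero on $\cD(M)$ by Theorem \ref{nonvanishing} and continuous by Proposition \ref{continuity}. This proves the first claim. Let $(g',K')$ be the data on another Cauchy hypersurface, parametrized as in Lemma \ref{path}. Then $\sigma_a(g',K')=\sigma_a(g,K)$. By \eqref{integrated}, applied to $(g',K')$, the function $\tr_{g'}K'$ has this sign somewhere on $X$, and hence somewhere on $M$.
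\end{proof}

\begin{proof}[Proof of Theorem \ref{main-sign}]
Set $\sigma_j=\sigma_{a_j}$ for the test classes of Proposition \ref{test-exist}. Statements (1) and (2) follow from Theorem \ref{one-class}, and (3) is Proposition \ref{realization}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-open}]
By (1) and (3) of Theorem \ref{main-sign}, the $2^k$ fibres of $\sigma$ in $\cV_\Lambda(M)$ are open, closed and non-empty. On all but two of them, $\sigma$ has both an entry $+1$ and an entry $-1$. For such data, (2) shows that the mean curvature of each Cauchy hypersurface is positive at one point and negative at another.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-symmetric}]
Let $(X,a)$ be any test class. Let $X'\to M$ be the pull-back of $X\to M$ by $\Phi$, and let $\Phi':X'\to X$ be the induced diffeomorphism. With $a'=-\Phi'^*a$, the pair $(X',a')$ is again a test class. By \eqref{reversal}, the symmetry of the data and the diffeomorphism invariance of the drift,
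\[
c(a';g,H)=-c(\Phi'^*a;g,-H)=-c(\Phi'^*a;\Phi^*g,\Phi^*H)=-c(a;g,H).
\]
Thus $(g,K)$ lies in the set $\{\sigma_{a'}=-\sigma_a\}\subset\cD(M)$. By Theorem \ref{one-class} this set is open and closed, and all its elements have the asserted property.
\end{proof}

\end{document}
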